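# Instance optimality of adaptive unfitted methods for elliptic interface problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the standard adaptive loop with Dörfler marking is instance optimal for the unfitted hybrid high-order (HHO) method of Burman and Ern, for CutFEM, and for the cut interior penalty method. The total error on each computed mesh is at most a constant times that on any bisection mesh with a fixed fraction as many cells. This holds for Lipschitz interfaces, in every dimension, for every polynomial degree, every marking parameter $\theta\in(0,1)$, and all penalty parameters for which the scheme is coercive. The constants are independent of the cuts and of the coefficient contrast. The theorem appears to be new even for conforming finite elements without an interface.

## 1. Introduction

Unfitted methods discretize an interface problem on a mesh that ignores the interface. Burman and Ern [BE] constructed an unfitted HHO method with error $O(h^p)$, uniformly in the cuts and the contrast. This estimate requires a resolved $C^2$ interface and a piecewise $H^{p+1}$ solution. If the interface has corners, the solution is generally singular, and high order pays off only on well-graded meshes. We show that the standard adaptive algorithm finds such meshes.

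**Previous results.**

- *Unfitted methods.* A robust a priori theory is available for CutFEM [HH, Bu, BGSS], cut discontinuous Galerkin (DG) methods [GM] and unfitted HHO [BE, BCDE, BEM]. A posteriori estimators are given in [CLX, CG]. I know of no convergence proof for the resulting adaptive loops. Optimal rates are known for a different approach, a fictitious domain method with Lagrange multipliers [BBSV].
- *Fitted DG and HHO methods.* Optimal rates for interior penalty DG require a penalty that is large enough, possibly beyond what coercivity needs [BN]. For all coercive penalties, convergence without a rate is known [KG], as is contraction for lowest-order weakly penalized schemes [GG]. For HHO, convergence without a rate is proved in [CT].
- *Conforming methods.* Dörfler marking gives optimal algebraic rates for small $\theta$ [S1, CKNS, CFPP]. The restriction on $\theta$ is necessary in the axiomatic framework [DK]. Its removal for finite elements is the subject of the recent preprint [P1], and I claim no priority for that point.
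- *Instance optimality.* This is stronger than rate optimality. For algorithms without coarsening it is known in two dimensions, with a modified maximum marking [DKS, KS]. For maximum marking in higher dimensions, only rate optimality has been obtained [P2].

**New results.** To my knowledge, Theorem 2 is:

1. the first convergence and optimality theorem for adaptive unfitted methods of Nitsche or HHO type;
2. the first optimality theorem for HHO and symmetric interior penalty methods of arbitrary degree under coercivity alone, even without an interface;
3. the first instance optimality theorem for Dörfler marking, and the first without coarsening in dimension $d\ge3$, even for conforming elements.

**Method.** Refinement changes the penalties and the agglomerates, and an unfitted space need not contain an accurate conforming subspace. We therefore use neither quasi-orthogonality nor discrete reliability. They are replaced by a localization principle (Theorem 9): up to an arbitrarily small fraction of the global error, the estimator on any set of cells is controlled by the approximation error on cells of comparable size and position.

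The principle is in the spirit of interior estimates [NS]. Its proof adapts Dorronsoro's square function [Do], hole filling [Wi], and almost diagonal matrices [FJ]. The comparison with a competing mesh goes back to [S1], and the gluing in Lemma 10 is related to [DKS, Ve].

We assume exact integration and exact solves, and we count cells rather than operations. The constants are not explicit and may depend on $p$ and $\theta$.

## 2. Setting and main theorem

### 2.1 The problem

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz polytope. Domains are connected, and "Lipschitz" is meant in the sense of graphs. An interface $\Gamma\subset\Omega$ splits $\Omega$ into Lipschitz domains $\Omega_1,\Omega_2$, one of which has boundary $\Gamma$. We also allow $\Gamma=\emptyset$ and $\Omega_1=\Omega$.

Let $\kappa=\kappa_i$ on $\Omega_i$, with constants $0<\kappa_1\le\kappa_2$. For pairs $v=(v^1,v^2)$ put
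$$a(v,y)=\sum_i\kappa_i(\nabla v^i,\nabla y^i)_{\Omega_i},\qquad \|v\|_a^2=a(v,v).$$
Derivatives are taken cellwise when necessary. Given $f\in L^2(\Omega)$, $g_N\in L^2(\Gamma)$ and $g_D\in H^1(\Gamma)$, let $u\in H^1(\Omega_1)\times H^1(\Omega_2)$ satisfy $u=0$ on $\partial\Omega$, $u^1-u^2=g_D$ on $\Gamma$, and
$$a(u,\phi)=(f,\phi)+(g_N,\phi)_\Gamma\qquad\forall\phi\in H_0^1(\Omega).$$

### 2.2 Meshes

Let $\mathbb T$ be the set of conforming newest vertex bisection refinements of an admissibly labelled simplicial mesh $\mathcal T_0$. Let $\mathbb F$ be the set of all their closed cells. We use three known facts [BDD, S2, CKNS].

- The meshes are uniformly shape regular.
- Any two meshes have a common refinement in $\mathbb T$, their overlay, obtained by performing the bisections of both.
- If $\mathcal T_{j+1}$ is the coarsest refinement of $\mathcal T_j$ in which all cells of $\mathcal M_j\subset\mathcal T_j$ are bisected, then
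$$\#\mathcal T_k-\#\mathcal T_0\le C\sum_{j<k}\#\mathcal M_j.\tag{1}$$

Let $h_T=|T|^{1/d}$, and let $x_T$ be the barycenter of $T$. For $\mathcal A\subset\mathcal T$, let $\omega\mathcal A$ denote the cells of $\mathcal T$ touching $\mathcal A$, or their union. Its iterates are $\omega^n\mathcal A$.

Fix integers $p\ge1$ and $m\ge4$. Fix $\Lambda$ so large that $B_T=B(x_T,\Lambda h_T)$ satisfies $\omega^{m+2}T\subset\frac14B_T$ in every mesh. We make two assumptions.

- **(M1)** No ball $3B_T$ meets both $\Gamma$ and $\partial\Omega$.
- **(M2)** $\Gamma$ meets each mesh face in a set of surface measure zero.

The first corresponds to the condition $\operatorname{dist}(\Gamma,\partial\Omega)\ge2h$ in [BE]. The second makes traces unambiguous and holds for almost every translate of $\Gamma$. Cuts may be arbitrarily small, and $\Gamma$ may cross a cell any number of times.

Put $T^i=\operatorname{int}T\cap\Omega_i$, $\Gamma_T=\Gamma\cap T$ and $\mathcal T^i=\{T\in\mathcal T:T^i\ne\emptyset\}$. A cell is *cut* if it belongs to $\mathcal T^1\cap\mathcal T^2$.

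Constants in $\lesssim$ and $\simeq$ may depend on $d,p,m,\mathcal T_0$, on $\operatorname{dist}(\Gamma,\partial\Omega)$, on the Lipschitz, Poincaré and extension constants of the domains, and on the constants in (A1)–(A3) below. They never depend on $\kappa$, on the data, or on how $\Gamma$ cuts the cells.

### 2.3 Spaces and estimator

Fix $\mathcal T\in\mathbb T$. We use four spaces $Z\subset U\subset W\subset\widehat W$.

- $W$ consists of all families of polynomials $v_T^i$ of degree at most $p$, with $T\in\mathcal T^i$.
- $U$ consists of those $v\in W$ for which each $v^i$ is continuous on $\bigcup\mathcal T^i$ and vanishes on $\partial\Omega$.
- $Z$ consists of the continuous piecewise affine functions in $H_0^1(\Omega)$.
- $\widehat W=W\oplus\bigoplus_TD_T$, where the $D_T$ are finite-dimensional Hilbert spaces supplied by the scheme. They encode face unknowns for HHO and are zero for the other schemes.

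Let $s_T(v)$ be the norm of the $D_T$-component of $v$. Values and derivatives of $v$ refer to its $W$-component.

The skeleton $\mathcal S$ consists of $\Gamma$ and the face pieces $F\cap\overline{\Omega_i}$. Put $\mathcal S_T=\mathcal S\cap T$.

- On a face piece, $[\cdot]$ and $\{\cdot\}$ are the usual jump and average, both equal to the trace on $\partial\Omega$. There we set $\underline\kappa=\overline\kappa=\kappa_i$ and $g_D=g_N=0$.
- On $\Gamma$, the normal points into $\Omega_2$. We set $[v]=v^1-v^2$, $\{\kappa\partial_nv\}=\kappa_1\partial_nv^1$, $\underline\kappa=\kappa_1$ and $\overline\kappa=\kappa_2$.

For $v\in\widehat W$ define
$$
\begin{aligned}
\eta_T(v)^2={}&h_T^2\|\kappa^{-1/2}(f+\kappa\Delta v)\|_T^2
+h_T\|\overline\kappa^{-1/2}(g_N-[\kappa\partial_nv])\|_{\mathcal S_T\setminus\partial\Omega}^2\\
&+h_T^{-1}\|\underline\kappa^{1/2}(g_D-[v])\|_{\mathcal S_T}^2
+\kappa_1h_T\|\nabla_\Gamma(g_D-[v])\|_{\Gamma_T}^2+G_T(v)^2+s_T(v)^2 .
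\end{aligned}\tag{2}
$$
Here $G_T=0$ on uncut cells. On cut cells it is the ghost-penalty seminorm
$$G_T(v)^2=\sum_i\sum_{T'\in\omega^mT\cap\mathcal T^i}\kappa_ih_T^{-2}\|v_T^i-v_{T'}^i\|_T^2 .$$
Let $\eta_T^0$ be the seminorm obtained from (2) with zero data.

For a cell quantity $\mu_T$ we write $\mu(\mathcal A)=(\sum_{T\in\mathcal A}\mu_T^2)^{1/2}$, and likewise $\eta(v;\mathcal A)$ or $|v|_{\mathcal A}$. We omit $\mathcal A$ when it is $\mathcal T$. Set
$$|v|_T^2=\sum_{i:\,T\in\mathcal T^i}\kappa_ih_T^{-2}\|v_T^i\|_T^2+s_T(v)^2,\qquad \|v\|_h^2=\|v\|_a^2+\eta^0(v)^2 .$$

### 2.4 Admissible schemes

The symmetric Nitsche forms without penalty are
$$
\begin{aligned}
a_0(v,y)&=a(v,y)-(\{\kappa\partial_nv\},[y])_{\mathcal S}-(\{\kappa\partial_ny\},[v])_{\mathcal S},\\
\ell_0(y)&=(f,y)+(g_N,y^2)_\Gamma-(g_D,\kappa_1\partial_ny^1)_\Gamma .
\end{aligned}
$$
A scheme consists of a subspace $V\subset\widehat W$, a bilinear form $a_h$ and a linear form $\ell_h$. Its solution $u_h\in V$ satisfies $a_h(u_h,\cdot)=\ell_h$ on $V$. We call it *admissible* if the following hold with uniform constants.

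- **(A1) Locality.** There is a linear projection $\Pi$ of $\widehat W$ onto $V$ with $|\Pi v|_T\lesssim|v|_{\omega^{2m}T}$ for $v\in\widehat W$, and $|w-\Pi w|_T\lesssim G(w;\omega^{2m}T)$ for $w\in U$.
- **(A2) Coercivity.** $a_h(v,v)\gtrsim\|v\|_h^2$ for $v\in V$.
- **(A3) Consistency.** For $v,y\in V$,
$$|\ell_h(y)-a_h(v,y)-\ell_0(y)+a_0(v,y)|\lesssim\sum_T\eta_T(v)\,\eta^0(y;\omega^{2m}T).$$

These conditions concern one mesh at a time. Agglomerates, parameters, and even the type of scheme may change between adaptive steps.

**Proposition 1.** *The Burman–Ern HHO method with cell agglomeration, CutFEM, and the cut symmetric interior penalty method are admissible whenever their parameters give the usual uniform coercivity. The HHO stabilization may have any positive weight.*

Section 8 states these schemes and proves the proposition. For $\Gamma=\emptyset$ they are mixed-order HHO, conforming finite elements, and symmetric interior penalty DG.

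### 2.5 The main theorem

Define the *total error* of a mesh by
$$E(\mathcal T)^2=\min_{w\in U}\big(\|u-w\|_a^2+\zeta(w)^2\big)+\operatorname{osc}^2,$$
where
$$\zeta(w)^2=\sum_{T\text{ cut}}\Big(\frac{\kappa_1}{h_T}\|[u-w]\|_{\Gamma_T}^2+\kappa_1h_T\|\nabla_\Gamma[u-w]\|_{\Gamma_T}^2+\frac{h_T}{\kappa_2}\|g_N-[\kappa\partial_nw]\|_{\Gamma_T}^2+G_T(w)^2\Big),$$
$$\operatorname{osc}^2=\sum_i\sum_{T\in\mathcal T^i}\frac{h_T^2}{\kappa_i}\min_{q\in\mathbb P_{p-1}}\|f-q\|_{\widetilde T\cap\Omega_i}^2 .$$
Here $\widetilde T=\omega T$ for cut cells and $\widetilde T=T$ otherwise. The quantity $E$ does not depend on the scheme. The first and third terms of $\zeta$ are the interface terms in the error norm of [BE]. For $\Gamma=\emptyset$, $E$ is the usual best energy error plus data oscillation.

Choose an admissible scheme on each mesh, and write $\eta_{\mathcal T}(\mathcal A)=\eta(u_h;\mathcal A)$ and $\eta_k=\eta_{\mathcal T_k}$. Fix $\theta\in(0,1)$ and $C_{\rm mark}\ge1$.

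**Algorithm.** For $k=0,1,\dots$:

1. Solve on $\mathcal T_k$ and compute the indicators.
2. Choose $\mathcal M_k\subset\mathcal T_k$ with $\eta_k(\mathcal M_k)^2\ge\theta\eta_k^2$, of cardinality at most $C_{\rm mark}$ times the smallest possible.
3. Let $\mathcal T_{k+1}$ be the coarsest refinement in which all cells of $\mathcal M_k$ are bisected.

**Theorem 2.** *There are $C<\infty$ and $q<1$, depending only on $\theta$, $C_{\rm mark}$ and the quantities listed in §2.2, such that the following hold.*

**(a) Quasi-optimality.** *On every mesh, $\|u-u_h\|_a\lesssim\eta_{\mathcal T}\simeq E(\mathcal T)$.*

**(b) Linear convergence.** *$\eta_{k+n}\le Cq^n\eta_k$ for all $k,n\ge0$.*

**(c) Instance optimality.** *For every $k$ and every $\mathcal T^*\in\mathbb T$,*
$$\#\mathcal T_k-\#\mathcal T_0\ge C(\#\mathcal T^*-\#\mathcal T_0)\quad\Longrightarrow\quad E(\mathcal T_k)\le C\,E(\mathcal T^*).$$

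In particular, the algorithm attains every algebraic rate that any sequence of meshes in $\mathbb T$ attains. No regularity of $u$ is assumed.

## 3. Elementary tools

### 3.1 Geometry

Let $\Sigma=\Gamma\cup\partial\Omega$ and $\delta(x)=\operatorname{dist}(x,\Sigma)$. We use the following standard properties of Lipschitz domains, for $x\in\partial\Omega_i$ and $r\lesssim1$.

The set $B(x,r)\cap\partial\Omega_i$ has surface measure $\simeq r^{d-1}$. Both $\Omega_i$ and its complement occupy a fixed fraction of $B(x,r)$, and $|B(x,r)\cap\{\delta<t\}|\lesssim tr^{d-1}$. Flattening the boundary gives, for $v$ in $H^1$ and $BV$ respectively,
$$
\begin{aligned}
\min_c\|v-c\|_{L^2(B(x,r)\cap\Omega_i)}&\lesssim\|\nabla v\|_{L^{2d/(d+2)}(B(x,Cr)\cap\Omega_i)},\\
\min_c\|v-c\|_{L^1(B(x,r)\cap\Omega_i)}&\lesssim r\,|Dv|(B(x,Cr)\cap\Omega_i).
\end{aligned}\tag{3}
$$
Finally, each point of $\overline{\Omega_i}$ is the vertex of an open cone in $\Omega_i$, a translate of one of finitely many fixed cones associated with the charts.

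By shape regularity, the points of $\Omega$ within distance $ch_T$ of $T$ lie in $\omega T$. Hence cells within distance $\lesssim h_T$ of $T$ have size $\lesssim h_T$. By (M2), the cut cells cover $\Gamma$. If a point lies in no cut cell, the cells containing it lie in one subdomain and are connected through faces.

Call $T$ *$i$-fat* if $T^i$ contains a ball of radius $\varrho h_T$. For a sufficiently small fixed $\varrho$, **every cut cell has an $i$-fat cell in $\omega T$, for both $i$**. Indeed, take the cone at a point of $\Gamma\cap\operatorname{int}T$ and truncate it at length $ch_T$. It lies in $\omega T$, and it contains a ball of radius $\gtrsim h_T$ that avoids the boundedly many faces of $\omega T$. The same argument inside the inscribed ball of $T$ shows that every cell is fat for at least one $i$.

For $v\in H^1(\Omega_i)$ we have the one-sided trace inequality
$$\|v\|_{\partial T^i}^2\lesssim h_T^{-1}\|v\|_{\omega T\cap\Omega_i}^2+\|v\|_{\omega T\cap\Omega_i}\|\nabla v\|_{\omega T\cap\Omega_i}.\tag{4}$$
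To prove it, apply the fundamental theorem of calculus to $v^2$ along segments of length $ch_T$ in the cones. On $\Gamma$ use the graph direction. On a face use a direction in the cone that is uniformly transversal to that face.

For $y\in W+H^1(\Omega_1)\times H^1(\Omega_2)$ put
$$|y|_{*,T}^2=\sum_i\kappa_i\big(h_T^{-2}\|y^i\|_{T^i}^2+h_T^{-1}\|y^i\|_{\partial T^i}^2\big).$$
Inverse estimates on whole cells, $|\Gamma_T|\lesssim h_T^{d-1}$, and $\kappa_1\le\kappa_2$ give
$$\|v\|_{a,T}+\eta_T^0(v)+|v|_{*,T}\lesssim|v|_{\omega^mT}\qquad(v\in\widehat W).\tag{5}$$
Conversely, comparison with the polynomial of a fat neighbour gives, for $v\in W$,
$$|v|_T\lesssim|v|_{*,\omega T}+G_T(v),\qquad \sum_i\sum_{T\in\mathcal T^i}\kappa_i\|\nabla v_T^i\|_T^2\lesssim\|v\|_h^2.\tag{6}$$
Only the terms of $G_T$ with $T'\in\omega T$ are needed in (6).

**Lemma 3.** *For $v\in\widehat W$ there are $w\in U$ and $z\in Z$ with*
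$$|v-w|\lesssim\min\big(\eta(v),\eta^0(v)\big),\qquad \|z\|_h+|v-z|\lesssim\|v\|_h .$$

*Proof.* Define $w^i$ by averaging $v^i$ at the Lagrange nodes, with value zero on $\partial\Omega$. At a node of a cut cell $T$, the differences of the nodal values are controlled by $G_T(v)$. At any other node they are controlled, as usual, by jumps across whole faces. These terms and $s_T$ do not involve the data. This proves the first bound, and (5) gives $\|w\|_h\lesssim\|v\|_h$.

Let $z$ have the vertex values of $w^2$ where $w^2$ is defined, and those of $w^1$ elsewhere. A vertex $x$ at which both are defined belongs to a cut cell $T$. The function $w^1-w^2$ is continuous on the union of the cut cells, and $|\Gamma\cap\omega T|\simeq h_T^{d-1}$. Hence
$$h_T^{d-2}|(w^1-w^2)(x)|^2\lesssim h_T^{-1}\|[w]\|_{\Gamma\cap\omega T}^2+\sum_{T'\in\omega T\text{ cut}}\|\nabla(w^1-w^2)\|_{T'}^2 .$$
This discrepancy enters $|w-z|^2$ only with the weight $\kappa_1$. Linear interpolation and (6) therefore give $|w-z|\lesssim\|w\|_h$. Now use (5). ∎

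In particular $\|\cdot\|_h$ is a norm, so admissible schemes are uniquely solvable.

### 3.2 Residuals

Define
$$\mathsf R(v;y)=(f,y)+(g_N,y^2)_\Gamma-a(v,y)+(\{\kappa\partial_nv\},[y])_{\mathcal S},$$
and let $\mathsf R^0$ be the same expression with zero data. For $\phi\in H_0^1(\Omega)$ we have $\mathsf R(v;\phi)=a(u-v,\phi)$ and $\mathsf R^0(v;\phi)=-a(v,\phi)$.

Integration by parts on the sets $T^i$, which have finite perimeter, gives
$$\mathsf R(v;y)=(f+\kappa\Delta v,y)+(g_N-[\kappa\partial_nv],\bar y)_{\mathcal S\setminus\partial\Omega},$$
where $\bar y=\{y\}$ on faces and $\bar y=y^2$ on $\Gamma$. Thus
$$|\mathsf R(v;y)|\lesssim\sum_T\eta_T(v)|y|_{*,T}.\tag{7}$$
For discrete $y$ put
$$\mathsf N(v;y)=\ell_0(y)-a_0(v,y)=\mathsf R(v;y)+(\{\kappa\partial_ny\},[v]-g_D)_{\mathcal S}.$$
Then
$$|\mathsf N(v;y)|\lesssim\sum_T\eta_T(v)|y|_T,\qquad \mathsf N(v;z)=-\mathsf R^0(z;u-v)\quad(z\in Z).\tag{8}$$
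The inequality follows from (7) and inverse estimates. The identity follows from $\mathsf R(v;z)=a(u-v,z)$ and $[v]-g_D=-[u-v]$.

From now on, $\omega^*$ denotes $\omega^n$ for a bounded $n$ that may change from line to line. Write $\langle\mu,\nu\rangle=\sum_T\mu_T\,\nu(\omega^*T)$. This pairing is symmetric up to constants, and $\langle\mu,\nu\rangle\lesssim\mu(\mathcal T)\nu(\mathcal T)$. Define
$$\sigma_T(v)=|u-v|_{*,T}+\eta_T(v),\qquad b_T(y,z)=\eta_T^0(z)+|y-z|_T .$$
By (5) and (A1), for $w\in U$,
$$\sigma_T(v')\le\sigma_T(v)+C|v-v'|_{\omega^*T},\quad \sigma_T(\Pi w)\lesssim\sigma(w;\omega^*T),\quad \eta_T^0(y)\lesssim b(y,z;\omega^*T).\tag{9}$$

**Lemma 4.** *For $v,y,y'\in V$ and $z,z'\in Z$,*
$$|\ell_h(y)-a_h(v,y)|\lesssim\langle\sigma(v),b(y,z)\rangle,\tag{10}$$
$$|a_h(y,y')-a(z,z')|\lesssim\langle b(y,z),b(y',z')\rangle.\tag{11}$$
*Consequently $|a_h(y,y')|\lesssim\|y\|_h\|y'\|_h$, and for every $w\in U$,*
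$$\|u_h-\Pi w\|_h+\eta(u_h)\lesssim\sigma(w).\tag{12}$$

*Proof.* For (10), use (A3), write $\mathsf N(v;y)=\mathsf N(v;y-z)-\mathsf R^0(z;u-v)$, and apply (7)–(9).

Replacing $v$ by $tv$ in (A3) and letting $t\to\infty$ shows that $|(a_h-a_0)(y,y')|\lesssim\langle\eta^0(y),\eta^0(y')\rangle$. Moreover,
$$a_0(y,y')=a(z,z')+a_0(z',y-z)+a_0(y,y'-z').$$
So (8) with zero data gives (11).

Choosing $z,z'$ by Lemma 3 gives the boundedness of $a_h$. In the same way, (10) gives $|a_h(u_h-\Pi w,y)|\lesssim\sigma(w)\|y\|_h$. Now (12) follows from (A2) and $\eta(u_h)\le\eta(\Pi w)+\eta^0(u_h-\Pi w)$. ∎

## 4. Cells of different size or position interact weakly

Let $\rho(T,T')$ be the hyperbolic distance between $(x_T,h_T)$ and $(x_{T'},h_{T'})$ in the upper half-space:
$$\cosh\rho(T,T')=\frac{|x_T-x_{T'}|^2+h_T^2+h_{T'}^2}{2h_Th_{T'}}.$$
For $\mathcal A\subset\mathbb F$ put $\mathcal N_K\mathcal A=\{T\in\mathbb F:\rho(T,\mathcal A)\le K\}$. When a mesh quantity is summed over this set, we intersect it with the mesh. Touching cells of one mesh are at bounded distance, and
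$$\#\mathcal N_K\{T\}\le C(K).\tag{13}$$

Consider a ball $B$ of radius $r\lesssim1$, centered in $\overline\Omega$, such that $3B$ does not meet both $\Gamma$ and $\partial\Omega$. Let $\mathcal P(B)$ be the affine functions if $B$ misses $\Sigma$, the constants if $B$ meets $\Gamma$, and $\{0\}$ if $B$ meets $\partial\Omega$. For $\phi\in H_0^1(\Omega)$ put
$$\gamma_B(\phi)=r^{-1}\min_{q\in\mathcal P(B)}\|\kappa^{1/2}(\phi-q)\|_{B\cap\Omega},\qquad\gamma_T=\gamma_{B_T}.$$
We claim that
$$\gamma_B(\phi)\lesssim\|\phi\|_{a,CB},\qquad\text{and}\qquad \gamma_B(\phi)^2\lesssim\int_{CB\cap\Omega}(\delta/r)^{1/d}\kappa|\nabla\phi|^2\quad\text{if }B\text{ meets }\Sigma.\tag{14}$$

If $B$ misses $\Sigma$, this is Poincaré's inequality. Otherwise, enlarge $B$ to a ball $B'$ of radius $2r$ centered on $\Sigma$. If it is centered on $\Gamma$, take the constant $q$ given by (3) for $\Omega_2$. Since $\Omega_2$ fills a fixed fraction of $B'$,
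$$\|\phi-q\|_{B'}\lesssim\|\nabla\phi\|_{L^{2d/(d+2)}(B')}+\|\phi-q\|_{B'\cap\Omega_2}.$$
As $\kappa_1\le\kappa_2$, we obtain $r\gamma_B(\phi)\lesssim\|\kappa^{1/2}\nabla\phi\|_{L^{2d/(d+2)}(CB\cap\Omega)}$. On $\partial\Omega$ the same bound follows by extending $\phi$ by zero. Hölder's inequality and $\int_{CB}\delta^{-1/2}\lesssim r^{d-1/2}$ now give (14).

We also need Caccioppoli's inequality. Suppose $e\in H_0^1(\Omega)$ satisfies $a(e,\cdot)=(F,\cdot)$, and let $q$ be the minimizer in $\gamma_B(e)$. Testing with $\chi^2(e-q)$, for a cutoff $\chi$ supported in $B$, gives
$$\|e-q\|_{a,\frac12B}\lesssim\gamma_B(e)+r\|\kappa^{-1/2}F\|_{B\cap\Omega}.\tag{15}$$

The minimizer $q$ depends linearly on $\phi$. Hence, for finite $\mathcal A\subset\mathbb F$, we can write $\gamma(\phi;\mathcal A)=\|\Psi_{\mathcal A}\phi\|$ with a bounded linear operator
$$\Psi_{\mathcal A}:(H_0^1(\Omega),a)\to\bigoplus_{T\in\mathcal A}L^2(B_T\cap\Omega).$$

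**Lemma 5.** *There is $c>0$ such that, for all finite $\mathcal A,\mathcal B\subset\mathbb F$,*
$$\|\Psi_{\mathcal B}\Psi_{\mathcal A}^*\|\lesssim\exp(-c\rho(\mathcal A,\mathcal B)).$$
*In particular, $\gamma(\phi;\mathbb F)\lesssim\|\phi\|_a$.*

*Proof.* Let $\mathbb F_l=\{T:2^{-l-1}<h_T\le2^{-l}\}$. Fixed dilates of the balls $B_T$, $T\in\mathbb F_l$, have bounded overlap.

First let $\mathcal A\subset\mathbb F_l$ and $\mathcal B\subset\mathbb F_j$. By taking adjoints, we may assume $h:=2^{-j}\le H:=2^{-l}$. Let $e=\Psi_{\mathcal A}^*\psi$ with $\|\psi\|=1$. We must bound $\gamma(e;\mathcal B)$.

We have $|a(e,\phi)|\le\gamma(\phi;\mathcal A)$ for all $\phi$. By (14), $\|e\|_a\lesssim1$. Taking $q=0$ in the definition of $\gamma_T$ shows that $a(e,\cdot)=(F,\cdot)$, where $\|\kappa^{-1/2}F\|\lesssim H^{-1}$ and $F$ vanishes outside $\bigcup_{T\in\mathcal A}B_T$.

*Step 1: different sizes.* Let $\Phi(t)=\|e\|_{a,\{\delta<t\}}^2$. For $t\le cH$, cover $\{\delta<t\}$ by balls $B(x,2t)$ with $t$-separated centers $x\in\Sigma$. Apply (15) and (14) on $B(x,4t)$, sum, and split the resulting integral at $\delta=\lambda t$. For $0<\lambda<1$ this gives
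$$\Phi(t)\le C_0\big(\lambda^{1/d}\Phi(\lambda t)+\Phi(C_0t)-\Phi(\lambda t)+t^2/H^2\big),$$
with $C_0\ge1$ independent of $\lambda$. Choose $\lambda$ so that $C_0\lambda^{1/d}=1/2$. Since $\Phi(\lambda t)\le\Phi(t)$,
$$\Phi(\lambda t)\le\frac{2C_0}{2C_0+1}\Phi(C_0t)+\frac{t^2}{H^2}.$$
Iteration from $\Phi\lesssim1$ yields $\Phi(t)\lesssim(t/H)^{4\vartheta}$ for all $t>0$, with some $\vartheta\in(0,\frac12)$.

Take $t=\sqrt{hH}$. By (14), the cells whose balls meet $\{\delta<t\}$ contribute at most $C\Phi(Ct)$ to $\gamma(e;\mathcal B)^2$. For the other cells, $\gamma_T(e)\lesssim h\|\kappa^{1/2}D^2e\|_{B_T}$. Interior regularity for the Laplacian gives
$$\|\kappa^{1/2}D^2e\|_{\Omega\cap\{\delta\ge t\}}\lesssim t^{-1}+H^{-1}.$$
Hence $\gamma(e;\mathcal B)\lesssim(h/H)^\vartheta$, that is,
$$\|\Psi_{\mathcal B}\Psi_{\mathcal A}^*\|\lesssim2^{-\vartheta|j-l|}.\tag{16}$$

*Step 2: different positions.* Let $D$ be the smallest distance between a barycenter from $\mathcal A$ and one from $\mathcal B$. Fix constants $C_1\gg C_2\gg1$, and suppose $D\ge C_1H$. Choose $n$ with $2^{-n}\le D/C_2<2^{1-n}$.

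Since $D\le\operatorname{diam}\Omega$ and $C_2$ is large, each $T\in\mathcal B$ has an ancestor $T'\in\mathbb F_n$. By the choice of the constants, $F=0$ on $B_{T'}$ and $CB_T\subset\frac12B_{T'}$.

Let $q$ be the minimizer in $\gamma_{T'}(e)$. Then $\gamma_T(e)\lesssim\|e-q\|_{a,CB_T}$. For constant $q$ this is (14). Otherwise $B_T$ misses $\Sigma$, and it is Poincaré's inequality. Sum over $T$, and use first (15) and then (16):
$$\gamma(e;\mathcal B)\lesssim\gamma(e;\mathbb F_n)\lesssim(H/D)^\vartheta.$$

*Step 3: summation.* Put $M=\max(H/h,D/H)$. Steps 1 and 2 bound the operator norm by $CM^{-\vartheta}$, and the formula for $\rho$ gives $\exp\rho(\mathcal A,\mathcal B)\lesssim M^3$. So
$$\|\Psi_{\mathcal B}\Psi_{\mathcal A}^*\|\lesssim2^{-\vartheta|j-l|/2}\exp(-\vartheta\rho(\mathcal A,\mathcal B)/6).$$
For general sets, split them according to the $\mathbb F_l$ and apply Schur's test to the blocks. Taking $\mathcal A=\mathcal B$ gives the last assertion. ∎

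We now transfer this decay to a mesh $\mathcal T$. Define a linear map $I:H_0^1(\Omega)\to Z$ by the following vertex values.

- On $\partial\Omega$, the value is zero.
- At a vertex of a cut cell, fix one such cell and a $2$-fat neighbour. Take the mean of $\phi$ over that neighbour's ball in $\Omega_2$.
- At any other vertex, fix a cell containing it. Take the value of the $L^2$-projection of $\phi$ onto affine functions on that cell.

The map $I$ does not depend on the values of $\kappa_1,\kappa_2$. It reproduces $\mathcal P(B_T)$ on $\omega^mT$. Each vertex value is taken from a region whose coefficient is at least as large as any weight with which that value enters $|\cdot|$. Therefore
$$|I\phi-q|_{\omega^mT}\lesssim h_T^{-1}\|\kappa^{1/2}(\phi-q)\|_{\omega^{m+2}T}\qquad(q\in\mathcal P(B_T)).\tag{17}$$
Define the seminorms
$$\alpha_T(\phi)=\eta_T^0(I\phi)+|\phi-I\phi|_{*,T}.$$

**Lemma 6.** *Let $\mathcal A,\mathcal B\subset\mathcal T$ and $\phi,e\in H_0^1(\Omega)$.*

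1. *$\|I\phi\|_h\lesssim\|\phi\|_a$ and $\alpha(\phi;\mathcal A)^2\lesssim\gamma(\phi;\mathcal A)\|\phi\|_a\lesssim\|\phi\|_a^2$.*
2. *$\alpha_T(I\phi)\lesssim\alpha(\phi;\omega^*T)$.*
3. *If $|a(e,\cdot)|\le\alpha(\cdot\,;\mathcal A)$, then $\|e\|_a\lesssim1$ and $\alpha(e;\mathcal B)\lesssim\exp(-c\rho(\mathcal A,\mathcal B))$, with a fixed $c>0$.*

*Proof.* 1. Use the minimizing $q$ in (17). Since $\eta_T^0(q)=0$, (5) gives
$$\eta_T^0(I\phi)+h_T^{-1}\|\kappa^{1/2}(\phi-I\phi)\|_{\omega T}+\|I\phi-q\|_{a,T}\lesssim\gamma_T(\phi).$$
If $q$ is not constant, then $T$ is uncut. An inverse estimate and Poincaré's inequality then give $\|q\|_{a,T}\lesssim\gamma_T(\phi)+\|\phi\|_{a,T}$. Thus $\|I\phi\|_h\lesssim\|\phi\|_a$ by Lemma 5. For the trace terms in $\alpha$, apply (4) to $\phi-I\phi$ and use Cauchy–Schwarz.

2. With $q=0$, (17) gives $\alpha_T(\psi)\lesssim|\psi|_{*,\omega^{m+2}T}$ for every $\psi$. Apply this to $\psi=\phi-I\phi$ and use the triangle inequality.

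3. Testing with $e$ gives $\|e\|_a\lesssim1$. By part 1 and Lemma 5,
$$\gamma(e;\mathcal B)=\sup_{\|\psi\|=1}a(e,\Psi_{\mathcal B}^*\psi)\le\sup_{\|\psi\|=1}\alpha(\Psi_{\mathcal B}^*\psi;\mathcal A)\lesssim\|\Psi_{\mathcal A}\Psi_{\mathcal B}^*\|^{1/2}.$$
Apply part 1 and Lemma 5 once more. ∎

## 5. Proof of Theorem 2(a)

For $w\in U$ put $\mathcal E(w)=\|u-w\|_a+\eta(w)$.

**Lemma 7.** *$\|u-u_h\|_a+\min_{w\in U}\mathcal E(w)\lesssim\eta(u_h)$.*

*Proof.* Lemma 3 and (5) give $w\in U$ with $\|u_h-w\|_a+\eta(w)\lesssim\eta(u_h)$.

Split $J=g_D-[w]\in H^1(\Gamma)$ using the hat functions and a fixed partition of unity for the charts. Extend each piece into $\Omega_1$ as a constant in the graph direction, and cut it off linearly at a small multiple of the local mesh size. The supports have bounded overlap. The sum $\psi\in H^1(\Omega_1)$ has trace $J$ on $\Gamma$, vanishes near $\partial\Omega$, and satisfies
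$$\kappa_1\|\nabla\psi\|^2\lesssim\kappa_1\sum_T\big(h_T^{-1}\|J\|_{\Gamma_T}^2+h_T\|\nabla_\Gamma J\|_{\Gamma_T}^2\big)\lesssim\eta(u_h)^2.$$
Then $\phi=u-w-(\psi,0)$ belongs to $H_0^1(\Omega)$, and $\|u-u_h-\phi\|_a\lesssim\eta(u_h)$. With $z=I\phi$,
$$a(u-u_h,\phi)=\mathsf R(u_h;\phi-z)+\mathsf N(u_h;z-\Pi z)+\mathsf N(u_h;\Pi z)-(\{\kappa\partial_nz\},[u_h]-g_D)_{\mathcal S}.$$
In view of Lemma 6(1), each term is $\lesssim\eta(u_h)\|\phi\|_a$. For the first use (7), and for the second use (8) and (A1). For the third use (A3) and the discrete equation. For the last use (6) and inverse estimates. Hence $\|\phi\|_a\lesssim\eta(u_h)$, and the lemma follows. ∎

The next lemma bounds the local approximation errors on all refinements by a single square-summable family.

**Lemma 8.** *Let $w\in U$ on $\mathcal T$. There are numbers $(\beta_T)_{T\in\mathbb F}$ with $\beta(\mathbb F)\lesssim\mathcal E(w)$ and the following property. On every refinement $\mathcal T'$ of $\mathcal T$, including $\mathcal T$ itself, there is $w'\in U_{\mathcal T'}$ with*
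$$\sigma_{\mathcal T'}(w';\mathcal A)^2\lesssim\mathcal E(w)\,\beta(\mathcal A)\qquad\forall\mathcal A\subset\mathcal T'.$$

*Proof.* By the extension theorem, $u^i-w^i=c_i+\phi_i$ on $\Omega_i$, where $\phi_i\in H_0^1(\Omega)$ and $\|\nabla\phi_i\|_\Omega\lesssim\|\nabla(u^i-w^i)\|_{\Omega_i}$. The constant $c_i$ is zero for the outer domain. With $I'$ the interpolant on $\mathcal T'$, put
$$w'^i=w^i+c_i+I'\phi_i .$$
Let $\bar\alpha,\bar\gamma$ denote $\alpha,\gamma$ for $\kappa_1=\kappa_2=1$. Since $u^i-w'^i=\phi_i-I'\phi_i$,
$$|u-w'|_{*,T}\le\sum_i\kappa_i^{1/2}\bar\alpha_T(\phi_i).$$
This also controls the third term of (2) for $w'$. Let $\tilde\eta_T$ consist of the remaining terms. With zero data they vanish on pairs $(c_i+q_i)_i$ with $q_i\in\mathcal P(B_T)$. So (5) and (17) give
$$\tilde\eta_{\mathcal T',T}(w')\le\tilde\eta_{\mathcal T',T}(w)+C\sum_i\kappa_i^{1/2}\bar\gamma_T(\phi_i).$$
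Let $t_T$ be the supremum of $\tilde\eta_{\mathcal T',T}(w)$ over all refinements $\mathcal T'$ containing $T$, or zero if there are none. Define
$$\beta_T=t_T+\sum_i\kappa_i^{1/2}\bar\gamma_T(\phi_i).$$
By Lemmas 5 and 6(1), it remains to prove $t(\mathbb F)\lesssim\eta(w)$.

Fix $\widehat T\in\mathcal T$ and consider its descendants $T$ of one generation, with $h_T=\lambda h_{\widehat T}$. The flux of $w$ does not jump across new faces inside $\widehat T$. The volume, flux and tangential terms carry positive powers of $h_T$, so their total is $\lesssim\lambda\eta_{\widehat T}(w)^2$.

A term of $G_T(w)$ involves a polynomial $q=w_{\widehat T}^i-w_{\widehat T'}^i$, where $\widehat T'\in\omega^m\widehat T\cap\mathcal T^i$ lies within distance $\lesssim h_T$ of $T$. The coarse hat functions of those vertices of $\widehat T$ not shared with $\widehat T'$ vanish on $\widehat T'$. They are therefore $\lesssim\lambda$ on $T$.

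It follows that either $\lambda\gtrsim1$, or $T$ lies within distance $\lesssim h_T$ of $\widehat T\cap\widehat T'$, where $q$ vanishes. In both cases $\|q\|_{L^\infty(T)}\lesssim\lambda\|q\|_{L^\infty(\widehat T)}$. Hence $G_T(w)^2\lesssim\lambda^dG_{\widehat T}(w)^2$. Only $\lesssim\lambda^{1-d}$ of the descendants are cut.

The generation thus contributes $\lesssim\lambda\eta_{\widehat T}(w)^2$ to $t(\mathbb F)^2$. Sum the geometric series, and then sum over $\widehat T$. ∎

Lemmas 7 and 8 and (12) give
$$\eta_{\mathcal T}\simeq\min_{w\in U}\mathcal E(w)\simeq\min_{w\in U}\sigma(w),\qquad \eta_{\mathcal T'}\le C_{\rm mon}\eta_{\mathcal T}\quad\text{if }\mathcal T'\text{ refines }\mathcal T.\tag{18}$$

It remains to show that $\mathcal E(w)\simeq\|u-w\|_a+\zeta(w)+\operatorname{osc}$ for $w\in U$. Clearly $\zeta(w)\le\eta(w)$. Choosing $q=-\kappa_i\Delta w_T^i$, and using $G_T$ on cut cells, gives $\operatorname{osc}\lesssim\eta(w)$.

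For the converse, the standard bubble function estimates [Vf] bound the residuals on uncut cells and on faces between them. Flux jumps on faces of a cut cell $T$ are bounded by $G_T(w)$. For the volume residual of a cut cell, let $q$ be the minimizer in $\operatorname{osc}$, and let $B\subset\Omega_i$ be the ball of an $i$-fat neighbour $T'$. Then
$$\kappa_i^{-1/2}h_T\|q+\kappa_i\Delta w_T^i\|_T\lesssim\kappa_i^{-1/2}h_T\|q+\kappa_i\Delta w_{T'}^i\|_B+G_T(w).$$
A bubble on $B$ bounds the first term on the right by a constant times $\|u-w\|_{a,B}+\kappa_i^{-1/2}h_T\|f-q\|_B$. This proves Theorem 2(a). ∎

## 6. The localization principle

**Theorem 9.** *For every mesh, every admissible scheme, every $w\in U$, every $\mathcal M\subset\mathcal T$ and every $K\ge1$,*
$$\eta(u_h;\mathcal M)^2\lesssim\sigma(w)\,\sigma(w;\mathcal N_K\mathcal M)+K^{-1/4}\sigma(w)^2 .$$
*The constant is independent of $K$ and $\mathcal M$.*

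*Proof.* By (12) we may assume that $K$ is large and $\sigma(w)>0$. By homogeneity, assume $\sigma(w)=1$. Let $\xi=u_h-\Pi w$. By (12) and Lemma 3 there is $z\in Z$ with $\|z\|_h+b(\xi,z)\lesssim1$.

*Step 1: splitting the discrete error by its sources.* For $\phi\in H_0^1(\Omega)$ put $y=\Pi I\phi$. By (A1), $b_T(y,I\phi)\lesssim\alpha(\phi;\omega^*T)$. Write
$$a(z,\phi)=-\mathsf R^0(z;\phi-I\phi)+\big(a(z,I\phi)-a_h(\xi,y)\big)+a_h(\xi,y).$$
Estimate the three terms by (7), (11) and (10), respectively. This gives
$$|a(z,\phi)|\le\sum_T\mu_T\alpha_T(\phi),\qquad \mu_T=C\big(b(\xi,z;\omega^*T)+\sigma(w;\omega^*T)\big),$$
with $\mu(\mathcal T)\lesssim1$.

Let $v=\xi-Iz\in\widehat W$. By (6) and Lemma 6(1),
$$|v|\lesssim|\xi-z|+\alpha(z)+\eta^0(z)\lesssim1.$$
We may therefore enlarge $\mu$ so that also $|v|_T\le\mu_T$, keeping $\mu(\mathcal T)\lesssim1$.

By Hahn–Banach, a functional dominated by a finite sum of seminorms is a sum of functionals dominated by the individual seminorms. Taking Riesz representatives, we obtain $e_T\in H_0^1(\Omega)$ with
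$$z=\sum_Te_T,\qquad|a(e_T,\phi)|\le\mu_T\alpha_T(\phi).$$
For $\mathcal X\subset\mathcal T$, let $v_{\mathcal X}$ equal $v$ on the cells of $\mathcal X$ and zero elsewhere. Put
$$e_{\mathcal X}=\sum_{T\in\mathcal X}e_T,\qquad z_{\mathcal X}=Ie_{\mathcal X},\qquad \xi_{\mathcal X}=\Pi(z_{\mathcal X}+v_{\mathcal X}),\qquad \nu_T^{\mathcal X}=\alpha_T(e_{\mathcal X})+|v_{\mathcal X}|_T .$$
The map $\mathcal X\mapsto\xi_{\mathcal X}$ is additive, and $\xi_{\mathcal T}=\Pi\xi=\xi$. Since $|a(e_{\mathcal X},\cdot)|\le\mu(\mathcal X)\alpha(\cdot\,;\mathcal X)$, Lemma 6, (A1) and (5) give
$$\|\xi_{\mathcal X}\|_h\lesssim\mu(\mathcal X),\qquad b_T(\xi_{\mathcal X},z_{\mathcal X})\lesssim\nu^{\mathcal X}(\omega^*T),\qquad \nu^{\mathcal X}(\omega^*\mathcal Y)\lesssim\exp(-c\rho(\mathcal X,\mathcal Y))\tag{19}$$
for all $\mathcal X,\mathcal Y\subset\mathcal T$.

*Step 2: choosing a gap.* Let $L=\lfloor\sqrt K\rfloor$. Consider the $L$ disjoint rings
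$$\{T\in\mathcal T:jL<\rho(T,\mathcal M)\le(j+1)L\},\qquad0\le j<L.$$
One of them, $\mathcal G$, satisfies $\mu(\mathcal G)\lesssim L^{-1/2}$. Let $\mathcal A$ consist of the cells closer to $\mathcal M$ than this ring, and $\mathcal B$ of those farther away. Then
$$\mathcal M\subset\mathcal A,\qquad \mathcal A\cup\mathcal G\subset\mathcal N_K\mathcal M,\qquad \rho(\mathcal A,\mathcal B)\ge L.$$
Put $\varepsilon=\exp(-cL/2)$. Every cell is at distance at least $L/2$ from $\mathcal A$ or from $\mathcal B$. So (19) implies
$$\langle\nu^{\mathcal A},\nu^{\mathcal B}\rangle\lesssim\varepsilon.\tag{20}$$

*Step 3: estimating the near part.* By coercivity,
$$\|\xi_{\mathcal A}\|_h^2\lesssim a_h(\xi,\xi_{\mathcal A})-a_h(\xi_{\mathcal G},\xi_{\mathcal A})-a_h(\xi_{\mathcal B},\xi_{\mathcal A}).$$
By (9), (10) and (19), the first term is
$$\lesssim\langle\sigma(w),\nu^{\mathcal A}\rangle\lesssim\sigma(w;\mathcal A\cup\mathcal G)+\varepsilon.$$
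By the boundedness of $a_h$, the second is $\lesssim\mu(\mathcal G)\lesssim L^{-1/2}$.

For the third, (11) and (20) give $|a_h(\xi_{\mathcal B},\xi_{\mathcal A})-a(z_{\mathcal B},z_{\mathcal A})|\lesssim\varepsilon$. Moreover,
$$a(z_{\mathcal B},z_{\mathcal A})=a(e_{\mathcal B},z_{\mathcal A})+\mathsf R^0(z_{\mathcal A};e_{\mathcal B}-z_{\mathcal B}).$$
By Lemma 6(2) and (19),
$$|a(e_{\mathcal B},z_{\mathcal A})|\lesssim\alpha(z_{\mathcal A};\mathcal B)\lesssim\nu^{\mathcal A}(\omega^*\mathcal B)\lesssim\varepsilon.$$
The residual term is $\lesssim\varepsilon$ by (7) and (20). Altogether,
$$\|\xi_{\mathcal A}\|_h^2\lesssim\sigma(w;\mathcal N_K\mathcal M)+K^{-1/4}.$$

*Step 4: conclusion.* We have
$$\eta(u_h;\mathcal M)\le\eta(\Pi w;\mathcal M)+\|\xi_{\mathcal A}\|_h+\|\xi_{\mathcal G}\|_h+\eta^0(\xi_{\mathcal B};\mathcal M).$$
By (9), the first term is $\lesssim\sigma(w;\mathcal N_K\mathcal M)\le1$. The third is $\lesssim L^{-1/2}$. The last is $\lesssim\varepsilon$ by (9) and (19). Squaring proves the theorem. ∎

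## 7. Convergence and instance optimality

### Proof of Theorem 2(b)

Fix $k$. Apply Lemma 8 on $\mathcal T_k$ to a minimizer of $\mathcal E$, so that $\beta(\mathbb F)\lesssim\eta_k$. For $j\ge k$, apply Theorem 9 on $\mathcal T_j$ with the resulting $w'$ and with $\mathcal M=\mathcal M_j$:
$$\theta\eta_j^2\le\eta_j(\mathcal M_j)^2\lesssim\eta_k^{3/2}\beta(\mathcal N_K\mathcal M_j)^{1/2}+K^{-1/4}\eta_k^2.$$
No cell is marked twice. By (13), each cell therefore belongs to at most $C(K)$ of the sets $\mathcal N_K\mathcal M_j$, and
$$\sum_{j\ge k}\beta(\mathcal N_K\mathcal M_j)^2\lesssim C(K)\eta_k^2.$$
Hence some $j\in[k,k+n)$ satisfies $\beta(\mathcal N_K\mathcal M_j)^2\lesssim C(K)\eta_k^2/n$. By (18),
$$\eta_{k+n}^2\lesssim\eta_j^2\lesssim\theta^{-1}\big((C(K)/n)^{1/4}+K^{-1/4}\big)\eta_k^2.$$
Choose first $K$ and then $n$, independently of $k$, so that $\eta_{k+n}\le\eta_k/2$. Iteration and (18) prove (b). ∎

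The next lemma shows that if a refinement reduces the error substantially, then almost all of the estimator lies near the cells that it refines.

**Lemma 10.** *For every $\epsilon>0$ there are $K$ and $\lambda>0$ with the following property. If $\mathcal T'$ refines $\mathcal T$ and $\eta_{\mathcal T'}\le\lambda\eta_{\mathcal T}$, then*
$$\eta_{\mathcal T}\big(\mathcal T\setminus\mathcal N_K(\mathcal T\setminus\mathcal T')\big)^2\le\epsilon\,\eta_{\mathcal T}^2.$$

*Proof.* By (18), choose $w\in U_{\mathcal T}$ and $w'\in U_{\mathcal T'}$ with $\sigma_{\mathcal T}(w)\lesssim\eta_{\mathcal T}$ and $\sigma_{\mathcal T'}(w')\lesssim\eta_{\mathcal T'}\lesssim\eta_{\mathcal T}$. Let $\mathcal R=\mathcal T\setminus\mathcal T'$ and $\mathcal F=\mathcal T\setminus\omega\mathcal R$.

Define $\tilde w\in U_{\mathcal T}$ as follows. At the Lagrange nodes of cells in $\mathcal F\cap\mathcal T^i$, the component $\tilde w^i$ has the values of $w'^i$. At the other nodes it has those of $w^i$. For $T\in\mathcal F$, the patch $\omega T$ is the same in both meshes. So (6) gives
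$$|\tilde w-w|\lesssim|w'-w|_{\mathcal F}\lesssim\sigma_{\mathcal T}(w)+\sigma_{\mathcal T'}(w')\lesssim\eta_{\mathcal T}.$$
By (9), $\sigma_{\mathcal T}(\tilde w)\lesssim\eta_{\mathcal T}$. For $T\notin\omega^{m+1}\mathcal R$ we have $\sigma_{\mathcal T,T}(\tilde w)=\sigma_{\mathcal T',T}(w')$.

Let $\mathcal M=\mathcal T\setminus\mathcal N_K\mathcal R$. For large $K$, the set $\mathcal N_{K/2}\mathcal M$ misses $\omega^{m+1}\mathcal R$. Theorem 9, applied with $\tilde w$, yields
$$\eta_{\mathcal T}(\mathcal M)^2\lesssim\eta_{\mathcal T}\eta_{\mathcal T'}+K^{-1/4}\eta_{\mathcal T}^2\le(\lambda+K^{-1/4})\eta_{\mathcal T}^2.\qquad∎$$

### Proof of Theorem 2(c)

Take $K$ and $\lambda\le1$ from Lemma 10 with $\epsilon=(1-\theta)/2$. By (b), fix $n$ such that $\eta_{j+n}\le\lambda\eta_j$ for all $j$.

Let $\mathcal R^*\subset\mathbb F$ be the set of cells bisected in passing from $\mathcal T_0$ to $\mathcal T^*$. Then $\#\mathcal R^*=\#\mathcal T^*-\#\mathcal T_0$. Suppose that
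$$\eta_k>C_{\rm mon}^2\lambda^{-1}\eta_{\mathcal T^*}.\tag{21}$$
By (18), this forces $\mathcal T^*\neq\mathcal T_0$.

Let $j<k$, and let $\mathcal T'$ be the overlay of $\mathcal T_j$ and $\mathcal T^*$. Then $\mathcal T_j\setminus\mathcal T'\subset\mathcal R^*$. By (18) and (21), $\eta_{\mathcal T'}\le\lambda\eta_j$.

Apply Lemma 10 twice, to the refinements $\mathcal T'$ and $\mathcal T_{j+n}$ of $\mathcal T_j$. It follows that
$$\mathcal X_j=\mathcal T_j\cap\mathcal N_K\mathcal R^*\cap\mathcal N_K(\mathcal T_j\setminus\mathcal T_{j+n})$$
satisfies $\eta_j(\mathcal X_j)^2\ge(1-2\epsilon)\eta_j^2=\theta\eta_j^2$. Therefore $\#\mathcal M_j\le C_{\rm mark}\#\mathcal X_j$.

A given cell belongs to $\mathcal T_j\setminus\mathcal T_{j+n}$ for at most $n$ values of $j$. By (13), a given cell therefore belongs to at most $nC(K)$ of the sets $\mathcal X_j$. All these sets lie in $\mathcal N_K\mathcal R^*$, which has at most $C(K)\#\mathcal R^*$ elements. By (1),
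$$\#\mathcal T_k-\#\mathcal T_0\lesssim\sum_{j<k}\#\mathcal M_j\le C_{\rm mark}\,n\,C(K)^2\,(\#\mathcal T^*-\#\mathcal T_0).$$
For a sufficiently large $C$, the hypothesis of (c) thus excludes (21). Part (a) converts the resulting bound on $\eta_k$ into the bound on $E(\mathcal T_k)$. ∎

## 8. Proof of Proposition 1

We first show that the usual stability norms control $\|\cdot\|_h$.

**Lemma 11.** *For each cut cell $T$ and each $i$, fix an $i$-fat cell $T_i^*\in\omega^mT$. Then, for $v\in\widehat W$,*
$$\|v\|_h^2\lesssim X^2:=\|v\|_a^2+\|(\underline\kappa/h)^{1/2}[v]\|_{\mathcal S}^2+s(v)^2+\sum_{T\text{ cut}}\sum_i\kappa_ih_T^{-2}\|v_T^i-v_{T_i^*}^i\|_T^2 .$$

*Proof.* Put $T_i^*=T$ for uncut $T\in\mathcal T^i$. Let $\bar v_T^i$ be the mean of $v^i$ over the ball of $T_i^*$ in $\Omega_i$. Equivalence of polynomial norms gives
$$\sum_i\sum_{T\in\mathcal T^i}\kappa_i\big(\|\nabla v_T^i\|_T^2+h_T^{-2}\|v_T^i-\bar v_T^i\|_T^2\big)\lesssim X^2.$$
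By inverse estimates, $X$ controls every term of $\eta^0(v)$ except possibly $G$. For $G$ it remains to compare the means.

Let $g$ be the piecewise constant function with value $|Dv^i|(T\cap\Omega_i)/|T|$ on each $T$. The total variation consists of cellwise gradients and face jumps, so $\kappa_i\|g\|^2\lesssim X^2$. Let $\mathsf M$ be the Hardy–Littlewood maximal operator. For a cut cell $T$ and $T'\in\omega^mT\cap\mathcal T^i$, (3) gives
$$|\bar v_T^i-\bar v_{T'}^i|\lesssim h_T^{1-d}|Dv^i|(CB_T\cap\Omega_i)\lesssim h_T\inf_T\mathsf Mg.$$
The last step uses that the cells meeting $CB_T$ have size $\lesssim h_T$. Square, multiply by $\kappa_ih_T^{d-2}$, sum, and use the $L^2$-boundedness of $\mathsf M$. ∎

### 8.1 CutFEM and cut DG

Take $\widehat W=W$, with $V=U$ for CutFEM and $V=W$ for DG. Set
$$a_h(v,y)=a_0(v,y)+\tau(\underline\kappa h^{-1}[v],[y])_{\mathcal S}+\tau_g\sum_i\sum_F\sum_{r=0}^p\kappa_ih_F^{2r-1}([\partial_n^rv^i],[\partial_n^ry^i])_F,$$
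$$\ell_h(y)=\ell_0(y)+\tau(\kappa_1h^{-1}g_D,[y])_\Gamma .$$
Here $F$ runs over the whole faces shared by two cells of $\mathcal T^i$, at least one of which is cut. We assume that $\tau,\tau_g>0$ make $a_h$ uniformly coercive in its usual norm, obtained by replacing $a_0$ with $a$.

For (A1), take nodal averaging or the identity. Condition (A3) follows from Cauchy–Schwarz and inverse estimates.

For (A2), consider the truncated cone of §3.1 for a cut cell $T$. The cells whose interiors meet it lie in $\mathcal T^i\cap\omega T$ and are connected through faces. They include $T$ and an $i$-fat cell. Follow such a chain from $T$ to its first $i$-fat cell $T_i^*$. All earlier cells are cut, so every face of the chain is penalized. The ghost penalty therefore controls $v_T^i-v_{T_i^*}^i$, and Lemma 11 gives (A2).

The same chain controls gradients on whole cells. Hence the coercivity assumption holds for every $\tau_g>0$ once $\tau$ exceeds a bound independent of the cuts and the contrast.

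### 8.2 The Burman–Ern method

Partition $\mathcal T$ into agglomerates $A$. Each is either a single uncut cell, or contains a cut cell, a $1$-fat cell and a $2$-fat cell, not necessarily distinct. We require $A\subset\omega^mT$ for every $T\in A$. Any such partition may be used.

The procedure of [BE, §6.2] produces one. First attach each cut cell that is not $1$-fat to a $1$-fat neighbour. Then attach each cut cell that is not $2$-fat, and was not chosen in the first step, to a $2$-fat neighbour. Since each cell is fat on at least one side, the resulting groups have the required cells. They are trees of depth at most two, so $m=4$ suffices.

The unknowns are a polynomial $v_A^i$ of degree $p$ for each side of $A$, and a polynomial of degree $p-1$ on each face piece of $\partial A$. The face unknowns $v_{\partial A}$ are single valued and vanish on $\partial\Omega$. Let $\pi$ be the $L^2$-projection onto the face polynomials. Define
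$$n_A(v,y)=a|_A(v,y)-(\kappa_1\partial_nv^1,[y])_{\Gamma\cap A}-(\kappa_1\partial_ny^1,[v])_{\Gamma\cap A}+\tau\kappa_1h_A^{-1}([v],[y])_{\Gamma\cap A}.$$
Fatness gives a uniform discrete trace inequality on each side of $A$. As in [BE], we can therefore fix $\tau$ so that, for polynomial pairs,
$$n_A(v,v)\simeq\|v\|_{a,A}^2+\kappa_1h_A^{-1}\|[v]\|_{\Gamma\cap A}^2.$$
Any such $\tau$ is allowed. The reconstruction is $v_A+L_Av$, where $L_Av$ is defined up to a constant by
$$n_A(L_Av,y_A)=-(\kappa\partial_ny_A,v_A-v_{\partial A})_{\partial A}\qquad\text{for all }y_A.$$
With any $\tau_s>0$, the scheme is
$$a_h(v,y)=\sum_A\Big(n_A(v_A+L_Av,y_A+L_Ay)+\frac{\tau_s}{h_A}\big(\kappa\pi(v_A-v_{\partial A}),\pi(y_A-y_{\partial A})\big)_{\partial A}\Big),$$
$$\ell_h(y)=\ell_0(y)+\sum_A\tau\kappa_1h_A^{-1}(g_D,[y])_{\Gamma\cap A}.$$
For $\tau_s=1$ this is the method of [BE] with face degree $k=p-1$.

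Embed its space in $\widehat W$ by setting $v_T^i=v_A^i$ for $T\in A\cap\mathcal T^i$. The $D_T$-component is $\pi(v_A-v_{\partial A})$ on $\partial T\cap\partial A$, with norm $\|(\kappa/h_T)^{1/2}\cdot\|$.

*(A1).* Given an element of $\widehat W$, take $v_A^i$ from a fixed $i$-fat cell of $A$. For each interior face carrying unknowns, fix one adjacent cell $T$. Define the face unknown as $\pi$ of the given polynomial on $T$, minus the given $D_T$-component. This defines a locally bounded projection onto $V$. For $w\in U$, the face unknowns are $\pi w$. Thus $w-\Pi w$ involves only differences of polynomials within an agglomerate, and these are controlled by $G$.

*(A2).* Normal derivatives of cell polynomials have degree $p-1$ on faces. So the discrete trace inequality gives $n_A(L_Av,L_Av)\lesssim s(v;A)^2$. Consequently,
$$a_h(v,v)\gtrsim\sum_An_A(v_A,v_A)+s(v)^2.$$
By fatness, $h_A^{-1}\|\kappa^{1/2}(v_A-\pi v_A)\|_{\partial A}^2\lesssim\|v\|_{a,A}^2$. Hence $a_h$ also controls the jumps of the cell polynomials across face pieces. Apply Lemma 11 with $T_i^*$ in the agglomerate of $T$. Its last term is then zero, and (A2) follows.

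*(A3).* Expand
$$
\begin{aligned}
n_A(v_A+L_Av,y_A+L_Ay)={}&n_A(v_A,y_A)+n_A(L_Av,L_Ay)\\
&-(\kappa\partial_ny_A,v_A-v_{\partial A})_{\partial A}-(\kappa\partial_nv_A,y_A-y_{\partial A})_{\partial A}.
\end{aligned}
$$
On a face piece between two agglomerates, with face unknown $v_F$, the two contributions $(\kappa\partial_ny_A,v_A-v_F)$ add up to
$$(\{\kappa\partial_ny\},[v])+([\kappa\partial_ny],\pi(\{v\}-v_F)).$$
On $\partial\Omega$ only the first term occurs. The same identities hold with $v$ and $y$ exchanged. Inside an agglomerate there are no face jumps.

Therefore $\ell_h(y)-a_h(v,y)$ differs from $\ell_0(y)-a_0(v,y)$ only by three kinds of terms:

- products of a flux jump and a $D_T$-component;
- terms bounded by $Cs(v;A)s(y;A)$;
- the terms $\tau\kappa_1h_A^{-1}(g_D-[v],[y])_{\Gamma\cap A}$.

Each is bounded locally by a product of $\eta(v)$ and $\eta^0(y)$. This proves (A3) and Proposition 1. ∎
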